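\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\renewcommand{\bar}{\overline}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\XX}{\mathfrak X}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ddb}{\sqrt{-1}\partial\overline\partial}
\newcommand{\owp}{\omega_{WP}}
\newcommand{\dwp}{d_{WP}}
\newcommand{\dgh}{d_{GH}}
\newcommand{\dal}{d_{\mathrm{alg}}}
\newcommand{\ke}{K\"ahler-Einstein }
\newcommand{\wpm}{Weil-Petersson }

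\title[Distances on the moduli space of Fano manifolds]{Weil-Petersson and Gromov-Hausdorff Distances on the Moduli Space of Fano K\"ahler-Einstein Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we prove that the Weil-Petersson metric on each component of the moduli space of Fano K\"ahler-Einstein manifolds has finite diameter, and that its completion is bi-H\"older homeomorphic to the normalization of the K-moduli compactification. We also show that the Weil-Petersson current is strictly positive and has H\"older continuous potentials. Finally, we prove that the equivariant Gromov-Hausdorff distance between the canonical circle bundles of two such manifolds is H\"older equivalent to their distance in a projective embedding of the moduli space.
\end{abstract}

\maketitle

\section{Introduction}

The algebraic compactification of the moduli space of curves can be recovered from its differential geometry. The \wpm metric is K\"ahler by a theorem of Ahlfors \cite{ahl}. Masur's analysis of its asymptotics \cite{mas} shows that it has finite diameter and that its completion is the Deligne-Mumford space of stable curves.

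In higher dimensions, the \wpm metric of a family of \ke manifolds was studied by Koiso \cite{koiso}, Siu \cite{siu}, Fujiki-Schumacher \cite{fs} and Schumacher \cite{sch}. Song, Sturm and Wang \cite{ssw} extended it, as a positive current, to the compactified moduli space of canonically polarized manifolds. For Fano manifolds, whose automorphism groups may be continuous and may jump, the local theory was developed by Cao, Sun, Yau and Zhang \cite{csyz}. Cao, Sun and Zhang \cite{csz} then carried it over to K\"ahler-Ricci solitons.

The global theory in the Fano case rests on the theorem of Donaldson and Sun \cite{ds} that Gromov-Hausdorff limits are algebraic. After the case of surfaces \cite{oss}, the work of Spotti-Sun-Yao \cite{ssy}, Li-Wang-Xu \cite{lwx19} and Odaka \cite{odaka} identified the space of these limits with a moduli space of K-polystable varieties. This space is projective by Xu-Zhuang \cite{xz}. The closest result to ours is due to Li, Wang and Xu \cite{lwx18}, who extended the \wpm form to it as a positive current with continuous potentials.

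These continuity statements come from compactness arguments and carry no rate. They show that the \wpm volume is finite, but they do not control distances. For instance, $1/\log(-\log|z|)$ is a continuous potential near $0\in\C$ of a metric for which the origin is infinitely far away. As far as we know, it has remained open whether Masur's theorem holds for Fano manifolds, and even whether the diameter is finite.

In this paper, we settle this problem in all dimensions, with no assumption on the automorphism groups. Let $M$ be a sufficiently small Zariski open subset of an irreducible component of the moduli space, or of any irreducible subvariety of it. Let $M^\nu$ be the normalization of its K-moduli compactification, with the distance $d_\nu$ given by a projective embedding. We prove in Theorem~\ref{comp} that
\[
C^{-1}d_\nu^{\,1/\gamma}\le \dwp\le C\,d_\nu^{\,\gamma}
\]
for some $C,\gamma>0$. Hence the \wpm completion of $M$ is $M^\nu$. This follows from two improvements of the theorem of Li, Wang and Xu: the \wpm form dominates a Fubini-Study form (Theorem~\ref{lower}), and its potentials are H\"older continuous (Theorem~\ref{holder}). We also make the identification of the Gromov-Hausdorff and algebraic compactifications quantitative. Theorem~\ref{gh} shows that it is bi-H\"older when the complex structure is recorded by the canonical circle bundle.

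Our starting point is the idea behind \cite{csyz,csz}. In the Kuranishi-divergence gauge, the symplectic form and the volume form do not move to first order, and the \wpm metric appears in the second variation of the volume form. We apply the first fact along paths, which turns \wpm length into a bound for the motion of pluri-anticanonical sections and of distance functions. The second fact makes the minimum of the Ding functional a \wpm potential, up to an explicit term.

We note that several other tools are borrowed. The use of Skoda's division theorem together with the partial $C^0$ estimate goes back to C.~Li \cite{chili}. Guo, Ko\l odziej, Song and Sturm \cite{gkss} used quantitative Kodaira embeddings to prove that \ke potentials are H\"older continuous on each fiber. Proposition~\ref{ext} is in the same spirit, but it controls an extension of the potential away from the fiber. The passage from H\"older potentials to H\"older distances is an argument of Y.~Li \cite{yli}. The comparison of eigenfunctions through kernels depending only on the distance is modeled on \cite{bik}.

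Section~\ref{gauge} collects the facts we need about the moduli space and the gauge. In Section~\ref{wp} we bound the \wpm metric from below, estimate its potential, and determine its completion. Section~\ref{ghsec} treats the Gromov-Hausdorff distance.

\section{The Moduli Space and the Kuranishi-Divergence Gauge}\label{gauge}

We consider Fano manifolds $X$ of dimension $n$ with a fixed Hilbert polynomial $\chi(X,K_X^{-k})$. There are finitely many such polynomials for each $n$. A \ke metric is normalized by $\mathrm{Ric}(\omega)=\omega$, and we put $V=\int_X\omega^n$ and $\mu=\omega^n/V$. The letters $C,c,\gamma$ denote positive constants which may change from line to line. They depend on fixed algebraic choices, but never on the individual \ke manifold.

\subsection{Anticanonical embeddings}
Fix a sufficiently divisible integer $r$ and give $H_m=H^0(X,K_X^{-rm})$ the $L^2$ norm defined by $\omega$ and $\mu$. We also view elements of $H_m$ as functions on the unit circle bundle $Y\subset K_X$. Let $\rho_m=\sum|e_i|^2$ for an orthonormal basis $\{e_i\}$ of $H_m$. In the next statement, the lower bound for all $m$ is due to K.~Zhang.

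\begin{theorem}{\bf (Donaldson-Sun \cite{ds}, K.~Zhang \cite{kz})}\label{berg}
We have $C^{-1}m^n\le\rho_m\le Cm^n$ for all $m\ge1$. Moreover, $\sup(|f|+|\nabla f|)\le C\|f\|_{L^2}$ for all $f\in H_1$.
\end{theorem}

We will also use H\"ormander's inequality
\begin{equation}\label{hor}
\|f\|_{L^2}\le C\|\bar\pa f\|_{L^2}\qquad\text{for } f\in C^\infty(X,K_X^{-r}),\ f\perp H_1.
\end{equation}

A \emph{frame} of $(X,\omega)$ is an orthonormal basis $s=(s_0,\dots,s_N)$ of $H_1$. It embeds $X$ in $\PP^N$. Put $\theta=\frac1r\ddb\log|z|^2$ on $\PP^N$ and $\phi=-\frac1r\log\rho_1$ on $X$. By Theorem~\ref{berg}, on $X$ we have
\begin{equation}\label{c0}
\omega=\theta+\ddb\phi,\qquad |\phi|\le C,\qquad \theta\le C\omega.
\end{equation}

The following theorem summarizes the known moduli theory. For (1), see \cite{xz} and \cite[Chapters 7--9]{xu}, together with the existence theorem \cite{cds,tian}. For (2), see \cite{ds,lwx19,odaka,ssy}. Part (3) is the main theorem of \cite{lwx18}.

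\begin{theorem}\label{mod}
For $r$ sufficiently divisible, the following hold.
\begin{enumerate}
\item The K-semistable $\mathbb Q$-Fano varieties embedded by $|-rK|$ form a locally closed subscheme $Z$ of the Hilbert scheme of $\PP^N$. They are projectively normal, and $\mathcal O(d)$ has no higher cohomology for $d\ge1$. Locally over $Z$, the bundle $\mathcal O(1)$ on the universal family is the $r$-th relative anticanonical bundle. There is a projective good quotient $q:Z\to\M^K$ by $PGL_{N+1}$. The closed orbits form a constructible set and correspond to the K-polystable varieties. The \ke manifolds form a Zariski open subset $\M\subset\M^K$.
\item The set $\K$ of Hilbert points of framed \ke manifolds has compact closure in $Z$. If $x_i\in\M$ converge to $x\in\M^K$, the corresponding manifolds converge in the Gromov-Hausdorff sense to the K-polystable variety over $x$ with its singular \ke metric. The metrics and complex structures converge smoothly on the regular locus, whose complement has Hausdorff codimension at least four.
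\item Over the closure $\bar\M$ of $\M$, the CM $\mathbb Q$-line bundle carries a continuous Hermitian metric. At points of $\M$ it is the metric induced, through the Deligne pairing, by the \ke volume form.
\end{enumerate}
\end{theorem}

We use (3) only after pulling back to a smooth variety, so the seminormalization taken in \cite{lwx18} plays no role. Fix a projective embedding of $\M^K$. Let $\omega_{FS}$ be the ambient Fubini-Study form and $\dal$ the restriction of the ambient distance.

For a framed \ke manifold, consider the Hermitian form
\[
G_d(P,Q)=\int_X\langle P(s),Q(s)\rangle\,d\mu
\]
on the fixed Hermitian space of homogeneous polynomials of degree $d$ in $N+1$ variables.

\begin{lemma}\label{gram}
The nonzero eigenvalues of $G_d$ lie in $[C_d^{-1},C_d]$. There is $d_0$ such that any two framed \ke manifolds, lying over $x,x'\in\M$, satisfy
\[
\dal(x,x')\le C\|G_{d_0}-G'_{d_0}\|.
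\]
\end{lemma}

\begin{proof}
The upper bound follows from Theorem~\ref{berg}. By \eqref{c0},
\[
G_d(P,P)\ge c_d\int_X|P(z)|^2|z|^{-2d}\,\theta^n.
\]
The form on the right depends continuously on the point of $Z$. Its kernel is the degree $d$ part of the ideal, which has constant dimension and equals $\ker G_d$. The lower bound now follows from the compactness of $\bar\K$.

For $d_0$ large, the degree $d_0$ part of the ideal embeds the Hilbert scheme in a Grassmannian. By the eigenvalue bound, the distance between $\ker G_{d_0}$ and $\ker G'_{d_0}$ is at most $C\|G_{d_0}-G'_{d_0}\|$. The morphism $q$ extends locally to a holomorphic map from an open subset of the Grassmannian to projective space. It is therefore Lipschitz on $\bar\K$.
\end{proof}

We need the \L ojasiewicz inequality in two forms \cite[\S2.6]{bcr}. Let $\sigma\ge0$ be a continuous semialgebraic function on a compact semialgebraic set.
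\begin{itemize}
\item[(L1)] If $f$ is continuous and semialgebraic on $\{\sigma>0\}$, then $|f|\le C\sigma^{-a}$ for some $a>0$.
\item[(L2)] If $f$ is continuous and semialgebraic on the whole set and vanishes on $\{\sigma=0\}$, then $|f|\le C\sigma^\gamma$.
\end{itemize}

\subsection{The gauge along a path}
Let $\pi:\XX\to B$ be a family of Fano manifolds over a complex manifold, with a smooth family of \ke metrics $\omega_b$. The volume forms $\mu_b$ define a Hermitian metric on $K_{\XX/B}^{-1}$. Its curvature form $\Omega$ restricts to $\omega_b$ on $X_b$. Let $v$ be the lift of a vector $\pa/\pa t$ which is $\Omega$-orthogonal to the fiber, and put $A=\bar\pa v|_{X_b}$. This tensor represents the Kodaira-Spencer class of $\pa/\pa t$.

The next proposition is essentially known \cite{sch,csyz,csz}. We include the proof to fix normalizations.

\begin{proposition}\label{kd}
\begin{enumerate}
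\item[(a)] $A\lrcorner\,\omega_b=0$ and $\mathrm{div}A=0$. Thus $A$ is harmonic, and the \wpm norm is $|\pa/\pa t|^2_{WP}=\int|A|^2d\mu_b$.
\item[(b)] The \wpm form is $\owp=-\frac1{(n+1)V}\pi_*\Omega^{n+1}$.
\item[(c)] Along a path $b(\tau)$, the fibers can be identified so that $\omega$, $\mu$ and the Hermitian line bundle $K^{-1}$ with its connection are independent of $\tau$. The complex structures $J_\tau$ then satisfy $\|\dot J\|_{L^2}\le C|\dot b|_{WP}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (a) and (b) we may assume $\dim B=1$. Locally $\Omega=\ddb F$ with $F=-\log\det(F_{\alpha\bar\beta})$. After lowering an index, $A$ is the symmetric tensor $-\nabla_{\bar\alpha}\nabla_{\bar\beta}F_t$. Differentiating the equation for $F$ gives, with operators acting along the fibers,
\[
(1+\Delta)F_t=0,\qquad (1+\Delta)F_{t\bar t}=|\pa\bar\pa F_t|^2.
\]
The Ricci identity then gives $\mathrm{div}A=-\bar\pa(1+\Delta)F_t=0$ and
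\[
(1+\Delta)|\bar\pa F_t|^2=|A|^2+|\pa\bar\pa F_t|^2.
\]
So the function $\eta=|\bar\pa F_t|^2-F_{t\bar t}$ satisfies $(1+\Delta)\eta=|A|^2$. Since $\Omega^{n+1}=-(n+1)\eta\,\omega_b^n\wedge\ii\,dt\wedge d\bar t$, integration over the fiber proves (b).

For (c), transport the fibers horizontally, and lift this transport to $K^{-1}_{\XX/B}$ with the Chern connection. The curvature $\Omega$ vanishes on a pair consisting of a horizontal and a vertical vector. Hence the fiberwise connection is preserved, and so is its curvature $\omega_b$. Finally, $\dot J$ is the Lie derivative of the fiberwise complex structure along $v+\bar v$, whose norm is a constant multiple of $|A|$.
\end{proof}

Let $\nu_b$ be any smooth family of volume forms, and write $\theta$ for the curvature form of the corresponding metric on $K^{-1}_{\XX/B}$. In our application this will be the form $\theta$ introduced above. The Ding functional of a bounded $\theta$-plurisubharmonic function $\psi$ on $X_b$ is
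\begin{gather*}
D_b(\psi)=-E_b(\psi)-\log\int_{X_b}e^{-\psi}\nu_b,\\
E_b(\psi)=\frac1{(n+1)V}\sum_{i=0}^n\int_{X_b}\psi\,(\theta+\ddb\psi)^i\wedge\theta^{n-i}.
\end{gather*}
It is unchanged by adding constants and is minimized by \ke potentials \cite{dt,bern}. Let $U(b)$ be its minimum. If $\mu_b=e^{-\psi_b}\nu_b$, then $U(b)=-E_b(\psi_b)$ and $\Omega=\theta+\ddb\psi$. Thus Proposition~\ref{kd}(b) gives
\begin{equation}\label{pot}
\ddb U=\owp+\frac1{(n+1)V}\pi_*\theta^{n+1}.
\end{equation}
In particular, $\owp$ does not depend on the smooth family of \ke metrics. Such families exist in the following situation (compare \cite{koiso,csyz}).

\begin{lemma}\label{smooth}
If every fiber of $\XX\to B$ admits a \ke metric and $h^0(X_b,TX_b)$ is constant, then every \ke metric on a fiber extends to a smooth family on the nearby fibers.
\end{lemma}

\begin{proof}
On the given fiber, let $\mathcal N=\R\oplus\ker(1+\Delta)$. Write $f$ for the Ricci potential of a metric $\omega$, normalized by $\int e^f\omega^n=V$. On $\mathcal N^\perp$, the linearization of $1-e^f$ in the K\"ahler potential is the invertible operator $1+\Delta$. After trivializing the family smoothly, the implicit function theorem gives a smooth family $\omega_b$ with $1-e^{f_b}\in\mathcal N$.

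The Futaki invariant of $X_b$ vanishes. So $1-e^{f_b}$ is orthogonal in $L^2(\omega_b^n)$ to the kernel of $\bar\pa\nabla^{1,0}$. This kernel has constant dimension, hence varies continuously, and it equals $\mathcal N\otimes\C$ on the given fiber. Therefore $f_b=0$ on nearby fibers.
\end{proof}

By a \emph{stratum} we mean a smooth connected locally closed subvariety $M\subset\M$ such that the closed orbits over $M$ form a smooth variety $Z_M$ and $q:Z_M\to M$ is a submersion. By constructibility and generic smoothness, every irreducible subvariety of $\M$ has a dense Zariski open subset which is a stratum.

The fibers of $Z_M\to M$ are single orbits of constant dimension, so Lemma~\ref{smooth} applies over $Z_M$. Any two local sections of $Z_M\to M$ give locally isomorphic families. Hence $\owp$ descends to a smooth form on $M$. We denote its length distance on $M$ by $\dwp$.

\section{The Weil-Petersson Metric}\label{wp}

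In this section, we first bound $\owp$ from below. We then extend \ke potentials off the fiber and use the extensions as test functions for the Ding functional on nearby fibers. This gives the H\"older continuity of the \wpm potential, from which we determine the completion.

\subsection{Strict positivity}

\begin{theorem}\label{lower}
There is $c>0$ such that $\owp\ge c\,\omega_{FS}$ on every stratum.
\end{theorem}

\begin{proof}
Take a short path $x(\tau)$ in a stratum and apply Proposition~\ref{kd}(c). The spaces $H_1(\tau)$ become a smooth family of subspaces of one Hilbert space. By parallel transport for the induced connection, we may choose frames $s(\tau)$ with $\dot s_i\perp H_1(\tau)$. Differentiating $\nabla s_i+\ii\,\nabla s_i\circ J_\tau=0$, we get
\[
2\bar\pa\dot s_i=-\ii\,\nabla s_i\circ\dot J.
\]
By \eqref{hor} and Theorem~\ref{berg}, $\|\dot s_i\|_{L^2}\le C\|\dot J\|_{L^2}\le C|\dot x|_{WP}$. The measure and the Hermitian metric are fixed, and the $s_i$ are uniformly bounded. So $\|\dot G_{d_0}\|\le C|\dot x|_{WP}$, and Lemma~\ref{gram} gives $|\dot x|_{FS}\le C|\dot x|_{WP}$.
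\end{proof}

\subsection{Extension of \ke potentials}
A general polynomial of degree $k$ which is bounded on $X$ need not be controlled on any neighborhood of size a power of $1/k$. We obtain such control by composing about $\log k$ polynomial maps of bounded degree.

\begin{proposition}\label{ext}
There is $\Lambda>2$ with the following property. For every framed \ke manifold $X\subset\PP^N$ and every $j\ge1$, there is a $\theta$-plurisubharmonic function $\psi_j$ on $\PP^N$ such that
\begin{enumerate}
\item[(a)] $|\psi_j-\phi|\le C2^{-j}$ on $X$;
\item[(b)] on the $\Lambda^{-j}$-neighborhood of $X$, the function $\psi_j$ is smooth and $\|\psi_j\|_{C^3}\le\Lambda^j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Define $\Phi_m:Y\to H_m^*$ by $\Phi_m(y)(f)=m^{-n/2}f(y)$. By Theorem~\ref{berg}, there is $c_0\in(0,1)$ such that
\begin{equation}\label{phim}
2c_0\le|\Phi_m|\le C\qquad\text{for all } m\ge 1.
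\end{equation}

We use Skoda's division theorem (\cite{skoda}, \cite[Chapter 11]{dem}) in the following form. Let $g_i$ be sections of a line bundle $L$ on $X$ with no common zero, and let $L'$ be a Hermitian line bundle of semipositive curvature. Then every holomorphic section $f$ of $K_X\otimes L'\otimes L^{n+2}$ can be written as $\sum g_ih_i$, with $h_i$ holomorphic and
\[
\int_X\frac{\sum|h_i|^2}{(\sum|g_i|^2)^{n+1}}\le(n+1)\int_X\frac{|f|^2}{(\sum|g_i|^2)^{n+2}}.
\]
The constant does not depend on the number of sections.

Let $k\ge1$ and $n+2\le l\le 2n+2$. Take $L=K_X^{-rk}$, $L'=K_X^{-1}\otimes L^{l-n-2}$ and $g_i=k^{-n/2}e_i$, where $\{e_i\}$ is an orthonormal basis of $H_k$. By \eqref{phim}, the solution of least norm defines linear maps $h_i:H_{lk}\to H_{(l-1)k}$ with $f=\sum g_ih_i(f)$ and $\sum\|h_i(f)\|^2\le C\|f\|^2$. Define a bilinear map $T_{k,l}:H_k^*\times H_{(l-1)k}^*\to H_{lk}^*$ by
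\[
T_{k,l}(a,a')(f)=\Big(\frac{l-1}l\Big)^{n/2}\sum_i a(e_i)\,a'(h_i(f)).
\]
Then, with $C$ independent of $k$,
\begin{equation}\label{bil}
|T_{k,l}(a,a')|\le C|a||a'|,\qquad \Phi_{lk}=T_{k,l}(\Phi_k,\Phi_{(l-1)k}).
\end{equation}

Put $W_j=\bigoplus_{l=1}^{n+1}H^*_{l2^j}$ and $\Psi_j=(\Phi_{l2^j})_{l=1}^{n+1}:Y\to W_j$. Given $a=(a_1,\dots,a_{n+1})\in W_j$, set $a_l=T_{2^j,l}(a_1,a_{l-1})$ for $n+2\le l\le2n+2$, and define
\[
Q_j(a)=(a_2,a_4,\dots,a_{2n+2})\in W_{j+1}.
\]
By \eqref{bil}, $\Psi_{j+1}=Q_j\circ\Psi_j$. For $l\le n+1$ and $f\in H_l$, let $P_f$ be the homogeneous polynomial of degree $l$ and least norm with $P_f(s)=f$. By Lemma~\ref{gram}, $\|P_f\|\le C\|f\|$. Define $R:\C^{N+1}\to W_0$ by $R_l(z)(f)=l^{-n/2}P_f(z)$. Then $\Psi_0=R\circ s$ on $Y$.

The images of $s$ and of all the $\Psi_j$ lie in balls of one fixed radius. On the balls whose radius is larger by $1$, the maps $R$ and $Q_j$ have a common Lipschitz constant $\Lambda_0\ge2$. Let $F_j:\C^{N+1}\to H^*_{2^j}$ be the first component of $Q_{j-1}\circ\dots\circ Q_0\circ R$. It is a homogeneous polynomial map of degree $2^j$, and $F_j\circ s=\Phi_{2^j}$.

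Suppose $|z-s(y)|\le c_0\Lambda_0^{-j-1}$ for some $y\in Y$. By induction on $i\le j$, the image of $z$ in $W_i$ lies within $c_0\Lambda_0^{i-j}$ of $\Psi_i(y)$. So \eqref{phim} gives $c_0\le|F_j(z)|\le C$. Now put
\[
\psi_j=\frac1{r2^j}\log|F_j(z)|^2-\frac1r\log|z|^2.
\]
On $X$ we have $\psi_j-\phi=\frac1{r2^j}\log|\Phi_{2^j}|^2$, which proves (a). Cauchy's estimates for maps into a Hermitian space do not depend on its dimension. They give (b) for a suitable $\Lambda$.
\end{proof}

\subsection{H\"older continuity of the \wpm potential}
Fix a stratum $M$ of positive dimension, with closure $\bar M\subset\M^K$. Let $\wt M\to\bar M$ be a projective resolution which is an isomorphism over $M$. By Theorem~\ref{mod}(3) and Proposition~\ref{kd}(b), a fixed multiple $u$ of a local weight of the CM metric is a continuous function on an open subset of $\wt M$, with $\ddb u=\owp$ on $M$. It follows that $u$ is plurisubharmonic. We call $u$ a \emph{\wpm potential}.

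\begin{theorem}\label{holder}
The \wpm potentials are H\"older continuous on $\wt M$.
\end{theorem}

We first set up the proof. Let $\wt Z$ be a resolution, isomorphic over $Z_M$, of the closure in $Z\times\wt M$ of the graph of $q|_{Z_M}$. Then $\wt Z$ is proper over $Z$, and $q$ extends to a dominant morphism $q:\wt Z\to\wt M$. The set $\K_M=\K\cap Z_M$ has compact closure in $\wt Z$, and $q(\K_M)=M$.

Fix $b_0$ in this closure. Choose regular functions which are coordinates near $b_0$, and let $B$ be a small closed ball centered at $b_0$. Let $\XX\subset B\times\PP^N$ be the universal family and $S\subset\XX$ the set of singular points of its fibers. We cut out $S$ in $\XX$ by polynomials $P_i(b,z)$, homogeneous of a common degree $e$ in $z$, and put
\[
\sigma=|z|^{-2e}\sum|P_i(b,z)|^2.
\]
An algebraic isomorphism between $\mathcal O(1)$ and the $r$-th relative anticanonical bundle turns the Fubini-Study metric into a smooth family of volume forms $\nu_b$ on $\XX\setminus S$, with curvature $\theta$. All these data are semialgebraic.

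The family is flat and proper, so $X_b$ varies continuously in the Hausdorff distance $d_H$. The fibers are reduced, so $\max_{X_b}\sigma\ge c$. By (L2),
\begin{equation}\label{haus}
d_H(X_b,X_{b'})\le C|b-b'|^\gamma.
\end{equation}

\begin{lemma}\label{tail}
For $b\in\K_M\cap B$ and $\delta>0$ we have $\mu_b\{\sigma<\delta\}\le C\delta^\gamma$. The function $U$ is bounded above on $Z_M\cap B$ and bounded on $\K_M\cap B$.
\end{lemma}

\begin{proof}
Here $\omega$, $\mu_b$ and $\phi$ come from a framed \ke manifold with Hilbert point $b$. By \eqref{c0}, for a suitable $C$ the function $\psi=\frac1{re}\log\sigma-\phi-C$ is $\omega$-plurisubharmonic and nonpositive, and its supremum is uniformly bounded below. The Green function of $\omega$ has a uniform lower bound \cite{bm}, so $\int\psi\,d\mu_b\ge-C$.

For $t>0$ let $\psi^t=\max(\psi,-t)$. Since $\omega$ minimizes the Ding functional,
\begin{align*}
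\log\int e^{-\psi^t}d\mu_b&\le-\frac1{(n+1)V}\sum_{i=0}^n\int\psi^t(\omega+\ddb\psi^t)^i\wedge\omega^{n-i}\\
&\le\frac{C+nt}{n+1}.
\end{align*}
Therefore $\mu_b\{\psi\le-t\}\le Ce^{-t/(n+1)}$, which is the first assertion.

Next, $U(b)\le D_b(0)=-\log\nu_b(X_b)\le C$ on $Z_M\cap B$. For $b\in\K_M\cap B$, the measures $\mu_b$ and $\nu_b/\nu_b(X_b)$ are uniformly comparable by \eqref{c0}. So for a fixed small $\delta$ we have $\nu_b(X_b)\le2\nu_b\{\sigma\ge\delta\}\le C$. It follows that $U(b)=D_b(\phi)\ge-C$.
\end{proof}

\begin{proposition}\label{oneside}
If $b\in\K_M\cap B$ and $b'\in Z_M\cap B$, then
\[
U(b')\le U(b)+C|b-b'|^\gamma.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{tail} we may assume that $\eps=|b-b'|>0$ is small. Lift the constant vector field $(b'-b)/\eps$ to the vector field $w$ on $\XX\setminus S$ whose $\PP^N$-component is normal to the fibers. Apply (L1) to the lifts of the coordinate vector fields. We find $a>0$ such that $w$, its first derivatives along the fibers, and $(L_w\nu)/\nu$ are all bounded by $C\sigma^{-a}$.

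Put $\delta=\eps^{1/(2a+2)}$ and $X_b^\delta=X_b\cap\{\sigma\ge\delta\}$. Since $\eps\delta^{-a-1}=\eps^{1/2}$, the flow of $w$ starting in $X^\delta_b$ stays in $\{\sigma\ge\delta/2\}$ up to time $\eps$. It gives an embedding $F:X_b^\delta\to X_{b'}$. As a map to $\PP^N$, it is within $C\eps^{1/2}$ of the inclusion in $C^1$, and
\begin{equation}\label{jac}
F^*\nu_{b'}=(1+O(\eps^{1/2}))\,\nu_b.
\end{equation}

Choose $\beta\in(0,1/2]$, independent of $b,b'$, so that both \eqref{haus} and $\mu_b(X_b\setminus X_b^\delta)$ are bounded by $C\eps^\beta$. By \eqref{c0}, the $\theta$-volume of $X_b\setminus X_b^\delta$ is at most $C\eps^\beta$. The two fibers have the same total volume, so this bound also holds for $X_{b'}\setminus F(X_b^\delta)$.

Let $j$ be the largest integer with $\Lambda^{(n+2)j}\eps^\beta\le1$. Let $\psi_j$ be the function given by Proposition~\ref{ext} for $X_b$. For small $\eps$, the fiber $X_{b'}$ lies in the $\frac12\Lambda^{-j}$-neighborhood of $X_b$. Both $E_b(\psi_j)$ and $E_{b'}(\psi_j)$ are integrals of one $2n$-form on this neighborhood, whose $C^1$ norm is at most $C\Lambda^{(n+1)j}$. Comparing them by means of $F$, we obtain
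\[
|E_{b'}(\psi_j)-E_b(\psi_j)|\le C\Lambda^{(n+1)j}\eps^\beta\le C2^{-j}.
\]
On $X_b$, the normalization of $e^{-\psi_j}\nu_b$ is uniformly comparable to $\mu_b$. So \eqref{jac} gives
\begin{align*}
\int_{X_{b'}}e^{-\psi_j}\nu_{b'}&\ge(1-C\Lambda^j\eps^\beta)\int_{X_b^\delta}e^{-\psi_j}\nu_b\\
&\ge(1-C2^{-j})\int_{X_b}e^{-\psi_j}\nu_b.
\end{align*}
Together with Proposition~\ref{ext}(a), these estimates yield
\[
U(b')\le D_{b'}(\psi_j)\le D_b(\psi_j)+C2^{-j}\le U(b)+C2^{-j}.
\]
By the choice of $j$, we have $2^{-j}\le C\eps^\gamma$.
\end{proof}

We have to transfer this estimate from $\wt Z$ to $\wt M$. The map $q$ need not be open, for instance where the automorphism group jumps. The maximum principle compensates for this.

\begin{lemma}\label{disc}
Let $q$ be a holomorphic map of generic rank $d$ from a neighborhood of $b_0\in\C^m$ to $\C^d$, and let $u$ be plurisubharmonic near $q(b_0)$. There are $a,\rho_0>0$ and a neighborhood $B'$ of $b_0$ such that, for $b\in B'$ and $0<\rho<\rho_0$,
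\[
\sup_{|x-q(b)|\le\rho^a}u(x)\le\sup_{|b'-b|\le2\rho}u(q(b')).
\]
\end{lemma}

\begin{proof}
Let $\mathcal J$ be a $d\times d$ minor of the Jacobian which is not identically zero. Choose a unit vector $\xi$ with $\mathcal J(b_0+t\xi)\not\equiv0$. By the Weierstrass preparation theorem,
\[
|\mathcal J(b+t\xi)|\ge c\prod_{i=1}^k|t-t_i(b)|
\]
for $b$ near $b_0$ and $t\in\C$ small. There is $\rho'\in[\rho/2,\rho]$ at distance at least $\rho/(4k+4)$ from every $|t_i(b)|$. Thus $|\mathcal J(b+t\xi)|\ge c\rho^k$ when $|t|=\rho'$.

For such $t$, the inverse function theorem shows that the image under $q$ of the ball of radius $\rho^{k+1}$ about $b+t\xi$ contains the ball of radius $\rho^{2k+2}$ about $q(b+t\xi)$, provided $\rho_0$ is small. For $|\zeta|\le\rho^{2k+2}$, the function $t\mapsto u(q(b+t\xi)+\zeta)$ is subharmonic. Hence
\[
u(q(b)+\zeta)\le\max_{|t|=\rho'}u(q(b+t\xi)+\zeta)\le\sup_{|b'-b|\le2\rho}u(q(b')).\qedhere
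\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{holder}]
We first deal with the last term of \eqref{pot}. Let $R_b(\xi_0,\dots,\xi_n)$ be the Chow form of $X_b$, chosen holomorphically in $b\in B$. By the Crofton and Poincar\'e-Lelong formulas (see \cite{sz}), that term equals $\ddb\chi$. Here $\chi(b)$ is a constant multiple of the integral of $\log|R_b|$ over a product of unit spheres.

For small $\gamma>0$, the integral of $|R|^{-\gamma}$ is bounded on compact sets of nonzero polynomials of the given multidegree. Moreover,
\[
\log|R_{b'}|-\log|R_b|\le\log\Big(1+\frac{C|b-b'|}{|R_b|}\Big)\le C|b-b'|^\gamma|R_b|^{-\gamma}.
\]
Hence $\chi$ is H\"older continuous on $B$.

Let $u$ be a \wpm potential near $q(B)$, shrinking $B$ if necessary. By \eqref{pot} and Lemma~\ref{tail}, the function $h=U-\chi-u\circ q$ is pluriharmonic and bounded above on $Z_M\cap B$. It extends to a plurisubharmonic function, and $\ddb h$ is supported on the analytic set $B\setminus Z_M$. So $\ddb h$ is an effective real divisor. If this divisor passed through $b_0$, then $h$ would tend to $-\infty$ at $b_0$. This is impossible, because $h$ is bounded on $\K_M\cap B$ and $b_0$ lies in the closure of that set. Thus $h$ is pluriharmonic near $b_0$.

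Proposition~\ref{oneside} and the continuity of $u$ now give
\[
u(q(b'))\le u(q(b))+C|b-b'|^\gamma
\]
for all $b'$ near $b_0$ and all $b\in\K_M$ near $b_0$. By Lemma~\ref{disc}, after decreasing $\gamma$,
\begin{equation}\label{up}
u(x')\le u(x)+C|x-x'|^\gamma
\end{equation}
whenever $x=q(b)$ for such a point $b$ and $x'$ is within a fixed distance of $x$.

Finitely many of these neighborhoods cover the closure of $\K_M$, and any two \wpm potentials differ by a smooth function. Since $q(\K_M)=M$, the estimate \eqref{up} holds uniformly for all $x\in M$. By density it holds for all $x\in\wt M$. Exchanging $x$ and $x'$ completes the proof.
\end{proof}

\subsection{The metric completion}
We give each projective variety the distance induced by a projective embedding. H\"older estimates descend along surjective morphisms.

\begin{lemma}\label{desc}
Let $f:N'\to N''$ be a surjective morphism of possibly reducible projective varieties, and let $\delta$ be a pseudometric on $N''$. If $\delta(f(x),f(y))\le Cd_{N'}(x,y)^\gamma$ for all $x,y$, then $\delta\le C'd_{N''}^{\,\gamma'}$ for some $C',\gamma'>0$.
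\end{lemma}

\begin{proof}
By (L2), there is $\beta>0$ such that every pair $(x,y)$ lies within $Cd_{N''}(f(x),f(y))^\beta$ of a pair $(x',y')$ with $f(x')=f(y')$. Now apply the triangle inequality.
\end{proof}

We can now prove the analogue of Masur's theorem.

\begin{theorem}\label{comp}
Let $M$ be a stratum, for example a sufficiently small Zariski open subset of an irreducible component of $\M$. Let $(M^\nu,d_\nu)$ be the normalization of $\bar M$. There are $C,\gamma>0$ such that
\[
C^{-1}d_\nu(x,y)^{1/\gamma}\le\dwp(x,y)\le C\,d_\nu(x,y)^\gamma\qquad\text{for all }x,y\in M.
\]
In particular, $(M,\dwp)$ has finite diameter, and its metric completion is bi-H\"older homeomorphic to the projective variety $M^\nu$.
\end{theorem}

\begin{proof}
Let $d=\dim M>0$, and let $\alpha$ be a H\"older exponent of the potentials. In a chart of $\wt M$, integration against a cutoff function gives
\[
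\int_{B_\rho}\Delta u\le C\rho^{2d-2+\alpha}
\]
for Euclidean balls $B_\rho$ and the Euclidean Laplacian. For $x\in M$, the function $f=\min(\dwp(x,\cdot),1)$ is locally Lipschitz on $M$ and satisfies $|\nabla f|^2\le C\Delta u$. As $\wt M\setminus M$ has real codimension at least two, $f$ lies in $W^{1,2}$ across this set. Morrey's lemma \cite[Theorem 7.19]{gt} bounds the $C^{\alpha/2}$ norm of $f$ independently of $x$. Hence $\dwp$ extends to a pseudometric on $\wt M$ with
\begin{equation}\label{mor}
\dwp\le C\,d_{\wt M}^{\,\alpha/2}.
\end{equation}

Next we show that this pseudometric vanishes on each fiber of $\wt M\to M^\nu$. Let $g$ be a holomorphic map from a neighborhood of the closed unit disc into such a fiber, with image in one chart. Using a local frame of the CM bundle which comes from $M^\nu$, we choose $u$ constant on the fiber. Take vectors $\zeta_i\to0$ with $g(0)+\zeta_i\in M$, and put $g_i=g+\zeta_i$. Each $g_i$ maps all but finitely many points of the disc into $M$.

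The subharmonic functions $u\circ g_i$ converge uniformly to a constant. So the integral of $g_i^*\owp$ over any smaller disc tends to zero. It follows that the functions $\dwp(g(0),g_i(\cdot))$ have Dirichlet energy tending to zero there. They converge uniformly by \eqref{mor}. Their limit $\dwp(g(0),g(\cdot))$ is therefore constant, and equal to zero.

The fibers are connected by Zariski's main theorem, so any two points of a fiber are joined by a chain of such discs. Thus $\dwp$ descends to $M^\nu$. The upper bound follows from \eqref{mor} and Lemma~\ref{desc}.

For the lower bound, consider a path in $M$ of small \wpm length $\ell$. By Theorem~\ref{lower}, its $\dal$-diameter is at most $C\ell$. So it lies in one of finitely many fixed compact subsets of affine open sets of $\bar M$. Over such an open set, the coordinate ring of $M^\nu$ has finitely many generators. Each generator satisfies a monic equation, of some degree $k$, whose coefficients are regular on the open set.

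Along the path these coefficients vary by at most $C\ell$. Hence the generator stays within $C\ell^{1/k}$ of the set of roots at the initial point. As the path is connected, the generator oscillates by at most $C\ell^{1/k}$. This proves that $d_\nu\le C\dwp^{\,\gamma}$.
\end{proof}

\section{The Gromov-Hausdorff Distance}\label{ghsec}

The Riemannian metric of $X$ does not distinguish $X$ from its complex conjugate, so we work with the circle bundle $Y$. It carries the Sasaki-Einstein metric $g_Y=a_ng_X+b_n\eta^2$, where $\eta$ is the connection form and $a_n,b_n$ depend only on $n$. For $x,x'\in\M$, let $\dgh(x,x')$ be the infimum of the Hausdorff distances between $Y$ and $Y'$, taken over all $S^1$-invariant metrics on $Y\sqcup Y'$ which extend the given ones.

Put $p=2n+1$. The manifolds $Y$ have positive Ricci curvature, bounded diameter and the same total volume. In particular, balls of radius $\rho\le1$ have volume at least $c\rho^p$.

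\begin{proposition}\label{ghwp}
On every stratum, $\dgh\le C\dwp^{\,1/(4n+4)}$.
\end{proposition}

\begin{proof}
Take a path of length $\ell>0$, parametrized by $[0,1]$. Apply Proposition~\ref{kd}(c) on finitely many subintervals, matching the \ke metrics at the endpoints by the uniqueness theorem \cite{bm}. We obtain a piecewise smooth family of $S^1$-invariant Einstein metrics $g_\tau$ on one manifold $Y$. They have a common normalized volume $\mu$, and $\int_0^1\|\dot g\|_{L^2}\,d\tau\le C\ell$.

For almost every $\tau$, the derivative $|\pa_\tau d_\tau(y,z)|$ is bounded by the integral of $|\dot g|$ along any minimal geodesic from $y$ to $z$. The segment inequality \cite[Theorem 2.11]{cc1} therefore gives
\[
\iint|d_0-d_1|\,d\mu\,d\mu\le\kappa:=C\ell.
\]
Let $Y^*$ be the invariant set of points $y$ with $\int|d_0-d_1|(y,z)\,d\mu(z)\le\sqrt\kappa$. Its complement has measure at most $\sqrt\kappa$.

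Choose $c$ so that balls of radius $\eps\le1$ have measure at least $c\eps^p$, and define $\eps$ by $c\eps^{p+1}=2\sqrt\kappa$. We may assume $\eps\le1$. Then $Y^*$ is $\eps$-dense for both metrics. Given $y,y'\in Y^*$, averaging over the $d_0$-ball of radius $\eps$ about $y$ gives a point $z$ in that ball with
\[
|d_0-d_1|(y,z)+|d_0-d_1|(y',z)\le\eps.
\]
Hence $d_1(y,y')\le d_0(y,y')+3\eps$, and the same holds with $d_0$ and $d_1$ exchanged. The formula $\inf_{z\in Y^*}\big(d_0(y,z)+d_1(z,y')\big)+2\eps$ then defines an invariant metric between the two copies of $Y$. So $\dgh\le3\eps$.
\end{proof}

\begin{proposition}\label{algh}
On $\M$ we have $\dal\le C\dgh^{\,\gamma}$.
\end{proposition}

\begin{proof}
Suppose $Y$ and $Y'$ are at Hausdorff distance less than $\eps$ for an invariant metric $d$ on $Y\sqcup Y'$. We may assume that $\eps$ is small. Write $v,v'$ for the Riemannian volumes and $v_p$ for the volume of the Euclidean unit ball. Put $\vartheta(y,\rho)=v(B(y,\rho))/(v_p\rho^p)$. By Bishop's inequality, $\vartheta\le1$.

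We first compare the two measures. Let $\mathcal B_a$ be the set of $y$ with $\sup_{B(y,a)}|\mathrm{Rm}|>a^{-2}$. By Cheeger and Naber \cite{cn}, $v(\mathcal B_a)\le Ca$ for $a\le1$. The $a$-neighborhood of $\mathcal B_a$ lies in $\mathcal B_{2a}$, so $\mathcal B_a$ is covered by $Ca^{1-p}$ balls of radius $a$. Outside $\mathcal B_a$ the injectivity radius is at least $ca$, and $\vartheta(y,\rho)\ge1-C\rho^2/a^2$. Taking $a=\sqrt\rho$ when $\rho\le1$, we get
\begin{equation}\label{def}
\int_Y(1-\vartheta(y,\rho))\,dv(y)\le C\rho^{1/2}\qquad\text{for all }\rho>0.
\end{equation}
The same statements hold for $Y'$.

Now take $\rho=\eps^{1/2}$ and $a=\eps^{1/4}$. Let $\Pi$ be the restriction of $(v_p\rho^p)^{-1}v\otimes v'$ to the pairs $(y,y')$ with $d(y,y')<\rho$. By Bishop's inequality, its marginals are at most $(1+C\eps^{1/2})v$ and $(1+C\eps^{1/2})v'$. By the covering above, the points of $Y$ within $\eps$ of $\mathcal B_a'$ have volume at most $Ca$. At all other points, the density of the first marginal is at least $1-C\eps^{1/2}$. Since $v(Y)=v'(Y')$, the marginals are within $C\eps^{1/4}$ of $v$ and $v'$ in total variation. Consequently, for every Lipschitz function $f$ on $Y\sqcup Y'$,
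\begin{equation}\label{meas}
\Big|\int_Yf\,dv-\int_{Y'}f\,dv'\Big|\le C\eps^{1/4}\big(\sup|f|+\mathrm{Lip}(f)\big).
\end{equation}

Next we compare energies. Let $k_t$ be the heat kernel of $Y$, and put
\[
\mathcal E_t(f)=\frac1t\langle f-e^{t\Delta}f,f\rangle=\frac1{2t}\iint k_t(y,z)|f(y)-f(z)|^2\,dv\,dv.
\]
Define $\mathcal E^0_t(f)$ in the same way with $k_t$ replaced by $\Gamma_t(d)=(4\pi t)^{-p/2}e^{-d^2/4t}$. By Cheeger and Yau \cite{cy}, $k_t\ge\Gamma_t(d)$. Laplacian comparison gives $\int k_t\,d^2\,dv\le2pt$. On the other hand,
\[
\int_Y\Gamma_t(d)\,d^2\,dv(z)=-\int_0^\infty\pa_\rho\big(\rho^2\Gamma_t(\rho)\big)\,v_p\rho^p\,\vartheta(y,\rho)\,d\rho,
\]
and the right side would equal $2pt$ if $\vartheta$ were $1$. Integrating in $y$ and using \eqref{def}, we find $\iint(k_t-\Gamma_t)\,d^2\le Ct^{5/4}$. Therefore
\[
0\le\mathcal E_t(f)-\mathcal E_t^0(f)\le Ct^{1/4}\,\mathrm{Lip}(f)^2.
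\]
The integrand of $\mathcal E^0_t$ is defined on $(Y\sqcup Y')^2$, so we may apply \eqref{meas} in each variable. If $\sup|f|+\mathrm{Lip}(f)\le C$ and $t=\eps^{1/(8p)}$, this gives
\begin{equation}\label{en}
|\mathcal E_t(f|_Y)-\mathcal E_t(f|_{Y'})|\le Ct^{1/4}+C\eps^{1/4}t^{-p}\le C\eps^\gamma.
\end{equation}

Finally, we compare frames. Sections of $K_X^{-r}$ are the functions of weight $r$ on $Y$. By the Bochner-Kodaira formula, $-\Delta$ acts on them as $\lambda+c\,\bar\pa^*\bar\pa$, where $\lambda$ and $c$ depend only on $n$ and $r$. So $H_1$ is the lowest eigenspace in weight $r$, and \eqref{hor} gives a uniform gap above $\lambda$.

Let $s$ be a frame of $X$. By Theorem~\ref{berg}, each $s_i$ extends to a uniformly bounded and uniformly Lipschitz function $f_i$ on $Y\sqcup Y'$. After averaging over $S^1$, we may assume that $f_i$ has weight $r$. By \eqref{meas} and \eqref{en},
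\[
\mathcal E_t(f_i|_{Y'})\le\frac{1-e^{-t\lambda}}t\,\|f_i\|^2_{L^2(v')}+C\eps^\gamma.
\]
The spectral gap shows that $f_i|_{Y'}$ is within $C\eps^{\gamma/2}$ of $H_1'$ in $L^2$. By \eqref{meas}, these functions are orthonormal for the normalized measure up to an error $C\eps^{1/4}$. As $\dim H_1'=\dim H_1$, there is a frame $s'$ of $X'$ with $\|s_i'-f_i\|_{L^2(v')}\le C\eps^\gamma$, after decreasing $\gamma$. All these functions are uniformly bounded. Applying \eqref{meas} to products of the $f_i$ and their conjugates, we obtain $\|G_{d_0}-G_{d_0}'\|\le C\eps^\gamma$. Lemma~\ref{gram} finishes the proof.
\end{proof}

\begin{theorem}\label{gh}
There are $C,\gamma>0$ such that
\[
C^{-1}\dal(x,x')^{1/\gamma}\le\dgh(x,x')\le C\,\dal(x,x')^\gamma\qquad\text{for all }x,x'\in\M.
\]
Thus the completion of $(\M,\dgh)$ is bi-H\"older homeomorphic to $\bar\M$.
\end{theorem}

\begin{proof}
The first inequality is Proposition~\ref{algh}. For the second, let $x_i\in\M$ converge to $x\in\bar\M$. By Theorem~\ref{mod}(2), any equivariant limit of the $Y_i$ contains, as an open subset, the canonical circle bundle over the regular locus of the variety over $x$. The complement has Hausdorff codimension at least four. By \cite[Theorem 3.7]{cc2}, the limit is the metric completion of this open subset with its length distance. So it depends only on $x$, and $\dgh$ extends to a continuous pseudometric on $\bar\M$.

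Choose a dense stratum $M$ in each irreducible component of $\bar\M$. By Proposition~\ref{ghwp} and \eqref{mor}, the pullback of $\dgh$ to the disjoint union of the resolutions $\wt M$ satisfies a H\"older bound. Lemma~\ref{desc} gives the second inequality.
\end{proof}

Passing to the quotients by $S^1$, we obtain a statement about the manifolds themselves.

\begin{corollary}
For each $n$ there are $C,a>0$ such that, for every $\eps\in(0,1)$, the set of all $n$-dimensional Fano \ke manifolds is covered by at most $C\eps^{-a}$ balls of radius $\eps$ in the usual Gromov-Hausdorff distance.
\end{corollary}

\begin{proof}
The usual Gromov-Hausdorff distance is at most $C\dgh\le C\dal^{\,\gamma}$. Projective space is covered by polynomially many balls of a given small radius, and only finitely many Hilbert polynomials occur.
\end{proof}

\begin{remark}
Our exponents come from \L ojasiewicz inequalities and from the constant in Theorem~\ref{berg}, so they are not explicit. The results concern the closure of the locus of smooth \ke manifolds. We do not treat components of the K-moduli space which contain no smooth member, or the \wpm metric of \cite{csz} for nontrivial solitons.
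\end{remark}

\end{document}
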